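\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\U}{{\rm U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ka}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\spa}{\mathfrak{sp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\w}{{\rm w}}
\newcommand{\Hom}{\operatorname{Hom}}
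\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\coev}{\operatorname{coev}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf The Plancherel formula for the doubles of twisted quantized
enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Plancherel formula for the quantized real simple Lie groups, that is,
for the Drinfeld doubles of the twisted quantized enveloping algebras
$\U'_q(\ka)$ with $0<q<1$. The regular representation is a direct integral over
the faces of an alcove. The representations lying over a face come from the
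discrete series of the corresponding centralizer. Their density is given
explicitly in terms of the $q$-Weyl denominator and the Macdonald--Koornwinder
weight. For $\U'_q(\spa_{2n})$ only the open face contributes, and the density is a
Laurent polynomial.

\medskip
\noindent{\it Mathematics Subject Classification:} 17B37, 22E46, 46L67, 81R10
\end{abstract}

\section{Introduction}

Let $(\g,\ka)$ be a symmetric pair of complex Lie algebras. Besides the
Drinfeld--Jimbo deformation, $\U(\ka)$ has a deformation $\U'_q(\ka)$ which is a
coideal subalgebra of $\U_q(\g)$. This {\it twisted quantized enveloping
algebra\/} is due to Gavrilik and Klimyk~\cite{gk} in the orthogonal case, to
Noumi~\cite{no} in the symplectic case, and to Letzter~\cite{l99} in general.
Molev~\cite{mo} classified the finite-dimensional irreducible representations of
$\U'_q(\spa_{2n})$ and showed that they deform those of $\spa_{2n}$; see
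Watanabe~\cite{wa} for other types.

Classically, the finite-dimensional representations of $\ka$ are the $K$-types of
a noncompact real group $G$. The central result of harmonic analysis on $G$ is
Harish-Chandra's Plancherel formula~\cite{hc}. Letzter~\cite{l00} proposed to
base a theory of quantum Harish-Chandra modules on $\U'_q(\ka)$. De
Commer~\cite{dc} then defined the quantization of $G$ as a $*$-algebra $\D$
generated by $\U'_q(\ka)$ and the quantized function algebra of the compact
symmetric space. It has an invariant integral and a regular
representation~\cite{dd1}. To our knowledge, this representation has been
decomposed in the literature only for complex groups, by Voigt and
Yuncken~\cite{vy}, and for $SL_2(\RR)$, by De Commer~\cite{dc2} building on
\cite{dd2}. Its spherical part is governed by Macdonald polynomials
\cite{no,l04}. See Gaudillot-Estrada~\cite{ge} for the present state of the
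subject.

In this paper we decompose the regular representation for all real forms of all
simple Lie algebras $\g$ and all $0<q<1$. For Hermitian pairs the coideal depends
on a parameter, and we treat its standard value only.

Let $\A$ be the closed alcove of the restricted root system. A point $\xi\in\A$
determines a real reductive subgroup $G_\xi\subset G$. We attach a $\D$-module
$\F_\xi(X)$ to each Harish-Chandra module $X$ of $G_\xi$. The main theorem
(Theorem~\ref{thm:main}) expresses the Plancherel trace as
\[
\tau(f)=\kappa\sum_{F}\int_F\ \sum_{\delta}\,d(\delta)\,J_\xi(\delta)\,
\tr\big(f\,|\,\F_\xi(\delta)\big)\,d\xi .
\]
Here $F$ runs over the open faces of $\A$, of all dimensions, and $\delta$ runs
over the discrete series of $G_\xi$ modulo its split center. The number $d(\delta)$ is
the formal degree, $\kappa$ is a normalizing constant, and $J_\xi(\delta)$ is an
explicit positive product. The
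modules $\F_\xi(\delta)$ are irreducible, unitary and pairwise non-isomorphic.
Thus the measure involves the discrete series of all the centralizers $G_\xi$,
including those which are not Levi subgroups of $G$.

Sections~\ref{sec:comp} and~\ref{sec:mon} prepare the representations. We pass
from the formal comparison theorem of De Commer, Neshveyev, Tuset and
Yamashita~\cite{dnty2} to real $q$. We then define $\F_\xi$ by the monodromy of
Knizhnik--Zamolodchikov equations with two reflecting ends, following the method
of Drinfeld~\cite{dr} and Enriquez~\cite{en}. For complex groups, a comparison of
quantum and classical unitary representations was obtained by Arano~\cite{ar} by
other means.

The Plancherel formula is proved in Sections~\ref{sec:ptr} and~\ref{sec:pl}. We
characterize $\tau$ by a partial trace property, in the spirit of the modified
traces of~\cite{gkp}, and write a candidate for it as a sum of contour integrals.
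We shift the contours by the residue method of Heckman and Opdam~\cite{ho,op};
cf.~\cite{bs}. The residues are never computed. Near each $\xi$ they are
identified with the residues occurring for $G_\xi$, whose sum is known from
Harish-Chandra's theorem.

\section{Definitions and preliminaries}\label{sec:def}

Fix $0<q<1$ and write $q=e^{\pi i\hbar}$ with $\hbar\in i\RR$. Let $U$ be a simply
connected compact simple Lie group with complexified Lie algebra $\g$, and let
$\theta\ne1$ be an involution of $U$. Put $K=U^\theta$ and $\g=\ka\oplus\p$. Let
$G\subset U_\CC$ be the real form with Cartan involution $\theta$, and let $MAN$
be a minimal parabolic subgroup, with $M\subset K$ and $\ag={\rm Lie}\,A\subset\p$.
Let $\h=\mathfrak t\oplus\ag$ be the real span of the coroots of a Cartan
subalgebra containing $\ag$.

We identify $\h$ with $\h^*$ by the invariant form for which short roots have
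square length $2$. Let $t\in\g\ot\g$ be the corresponding Casimir tensor and
$t^{\ka}$, $t^{\p}$, \dots\ its components. With $\mathsf m$ denoting
multiplication in $\U(\g)$, put $C^{\ka}=\mathsf m(t^{\ka})$, and so on.

Choose compatible positive systems in the root system $\mathcal R$ and the
restricted root system $\Sigma$. Let $W$ be the Weyl group of $\Sigma$, let
$m_\al$ be the multiplicity of $\al\in\Sigma$, and put
$\la_\al=(\la,\al)/(\al,\al)$. Write the half-sum of positive roots as
$\rho=\rho_M+\rho_A\in\mathfrak t\oplus\ag$. For an irreducible $M$-module $\si$,
let $\La_\si\in\mathfrak t$ be its highest weight plus $\rho_M$.

For $\xi\in i\ag$ we have $q^\xi=\exp(\pi i\hbar\,\xi)\in U$. The alcove
\[
\A=\{\xi\in i\ag\ |\ 0\leqslant\hbar\,(\al,\xi)\leqslant1\ \text{ for all }\al\in\Sigma^+\}
\]
is a fundamental domain for the group $\widetilde W=W\ltimes\Gamma$ generated by
the reflections in its walls. Distinct points of $\A$ give distinct double cosets
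$Kq^\xi K$ and non-conjugate elements $q^{2\xi}$ of $U$; see
\cite[Chapter~VII]{he1} and~\cite{ri}.

Let $G_\xi$ be the centralizer of $q^{2\xi}$ in $G$. It is the group of real
points of a connected reductive group. It contains $MA$, and its maximal compact
subgroup is $K_\xi=K\cap q^\xi Kq^{-\xi}$. Its complexified Lie algebra is
$\g_\xi=\ka_\xi\oplus\p_\xi$. Its root systems $\mathcal R_\xi$ and $\Sigma_\xi$
consist of the roots $\al$ with $q^{2(\al,\xi)}=1$. We denote their Weyl groups by
$W^\CC_\xi$ and $W_\xi$; the latter is the stabilizer of $\xi$ in $\widetilde W$.
The group $G_\xi$ depends only on the open face $F$ containing $\xi$. Its split
center has Lie algebra $\ag_F$, where $i\ag_F$ is parallel to $F$.

A {\it Harish-Chandra module\/} of $G_\xi$ is a $(\g_\xi,K_\xi)$-module of finite
length. We call it {\it real\/} if the infinitesimal characters of its composition
factors lie in $\h$. The normalized principal series is denoted by
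$I_\xi(\si,\eta)$, $\eta\in\ag_\CC$. We refer to \cite{kn,he2} for the classical
theory.

Equip $\U_q(\g)$ with its compact $*$-structure. Let $\C$ be the category of its
finite-dimensional unitary modules of type one, with simple objects $V_\mu$. Let
$B=\U'_q(\ka)$ be the standard (``no-parameter'') coideal of \cite{dnty1,dnty2}.
It is generated by the $K_\omega$ with $\omega\in\mathfrak t$, by $E_j,F_j$ for
the black nodes $j$ of the Satake diagram, and by the elements
\[
B_i=F_i-z_i\,q^{-(\bar\al_i,\bar\al_i)}\,T_{w_\bullet}(E_{i'})K_i^{-1}
\]
for the white nodes $i$. Here $\bar\al_i$ is the projection of $\al_i$ to $\ag$,
and $i\mapsto i'$ is the Satake involution. The constants $z_i$ are such that
$B_i$ becomes $F_i+\theta(F_i)$ at $q=1$. This is a $*$-subalgebra with
$\Delta(B)\subset B\ot\U_q(\g)$. The direct summands of the restrictions to $B$ of
objects of $\C$ form a right $\C$-module category $\M$.

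\begin{lem}\label{lem:sph}
For all $q>0$ we have $\dim V_\mu^B=\dim V_\mu^K\leqslant1$.
\end{lem}

\begin{proof}
Each $B_i$ is the sum of $F_i$ and an operator raising weights. By induction on
the height, a highest vector is cyclic for $B$. Since $B=B^*$, a nonzero invariant
vector has a nonzero component of weight $\mu$. Hence $\dim V_\mu^B\leqslant1$,
and equality forces $\mu\in\ag$. If $\al_i\in\ag$, then $B_i$ acts on the
$\al_i$-string through the highest vector by a tridiagonal matrix with zero
diagonal and nonzero adjacent entries. Such a matrix has a kernel only if
$(\mu,\al_i^\vee)$ is even. By the Cartan--Helgason theorem these conditions mean
that $V_\mu^K\ne0$. Conversely, for such $\mu$ an invariant vector exists for
generic $q$ by~\cite{l00}, and so for all $q$ by semicontinuity.
\end{proof}

Let $\Q$ be the span of the matrix coefficients $c_{v',v}(u)=\langle v',uv\rangle$
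with $v\in V^B$, $V\in\C$. It is a $*$-subalgebra of the quantized function
algebra of $U$. Up to the choice of left and right conventions, the quantized real
group of \cite{dc,dd1} is the $*$-algebra $\D$ generated by $\Q$ and $B$ with the
relations
\[
a\,b=b_{(1)}\,(a\triangleleft b_{(2)}),\qquad (a\triangleleft u)(u')=a(uu'),
\qquad a\in\Q,\ b\in B.
\]
By a {\it module\/} we mean a $\D$-module $Y$ whose restriction to $B$ is a direct
sum of objects of $\M$. It is {\it unitary\/} if it has an invariant inner
product.

Modules are the same as $\C$-module functors from $\M$ to its completion under
direct sums; cf.~\cite{dy}. Indeed, let $u_V$ be the unitary matrix of
coefficients of $V$. For a $B$-linear map $x:V\to V'$ the entries of
$u_{V'}\,x\,u_V^{-1}$ lie in $\Q$. So this matrix defines a $B$-linear map
\[
x_Y:Y\ot V\to Y\ot V'.
\]
The rule $x\mapsto x_Y$ respects composition, satisfies $(x\ot1)_Y=x_Y\ot1$, and
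gives $1\ot x$ on morphisms of $\C$. Conversely, such a rule is determined by the
maps $v_Y:Y\to Y\ot V$ with $v\in V^B$, whose entries define an action of the
$c_{v',v}$. Unitarity means that $(x^*)_Y=(x_Y)^*$.

For $E\in\C$ put $Y_E=\Hom_B(E,Y)$; in particular $Y_1=Y^B$. This functor is
represented by the projective module $P_E=\D\ot_BE=\Q\ot E$. The {\it Hecke
algebra\/} $\He_E$ is the algebra of natural endomorphisms of $Y\mapsto Y_E$. It is
a $*$-algebra, and $Y_E$ is a $*$-representation of it when $Y$ is unitary. We put
$Z=\He_1$; it is identified with the space of $B$-invariants in $P_1=\Q$.

The Haar state $\mathsf h$ of $\Q$ makes each $P_E$ unitary. These modules are the
building blocks of the regular representation~\cite{dd1}. If $\iota:E\to P_E$ is
the natural inclusion, the {\it Plancherel functional\/} is
\[
\tau(f)=\tr_q\big((\mathsf h\ot1)\circ f(\iota)\big),\qquad f\in\He_E,
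\]
where $\tr_q$ is the quantum trace on $E$. It is positive, and it is the analogue
of evaluation at the identity of $G$. To decompose the Hilbert space completion of
$P_E$ is to write $\tau$ as an integral of the characters $\tr(f\,|\,Y_E)$ of
irreducible unitary modules.

\section{Comparison of module categories}\label{sec:comp}
Let $\C_{KZ}$ be the category of finite-dimensional unitary $U$-modules with
Drinfeld's associator and the braiding given by the flip composed with $q^t$; see
\cite{dr,nt}. For a $K$-module $L$ and a $U$-module $V$ put
\[
R(L,V)=2\,t^{\ka}_{LV}+\tfrac12(C^{\ka}-C^{\p})_V .
\]
On $L\ot V\ot V'$ consider the equation
\begin{equation}\label{eq:cyc}
S'(x)=\hbar\Big(\frac{R(L,V)}{x}+\frac{t_{VV'}}{x-1}
+\frac{((1\ot\theta)t)_{VV'}}{x+1}\Big)S(x).
\end{equation}
Let $S_0\sim x^{\hbar R(L,V)}$ and $S_1\sim(1-x)^{\hbar t_{VV'}}$ be the solutions
normalized at $0$ and $1$. The unitary maps
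$\Psi=S_1^{-1}S_0:(L\ot V)\ot V'\to L\ot(V\ot V')$ make the finite-dimensional unitary
$K$-modules into a right $\C_{KZ}$-module category $\M_{KZ}$ \cite{en,dnty1}. The
residue at $0$ used in those papers differs from ours by the central element
$\frac12C^\g_V$, which does not affect $\Psi$.

We need the following part of the conjecture made in~\cite{dnty1}.

\begin{thm}\label{thm:comp}
There is a unitary equivalence of the pairs $(\C,\M)$ and $(\C_{KZ},\M_{KZ})$ which
preserves highest weights in $\C$ and the trivial object of $\M$.
\end{thm}

\begin{proof}
Let $q$ vary in $(0,\infty)$. Orthonormalizing a basis of Lusztig's lattice, we
realize $V_\mu$ on a fixed Hilbert space on which the generators act real
analytically in $q$, and classically at $q=1$. By Lemma~\ref{lem:sph} the spaces
$\Hom_B(V,V')=(V'\ot V^*)^B$ have constant dimension, so they form analytic vector
bundles.

Given a simple $K$-module $L$, choose a projection $e\in\End_K(V)$ onto a copy of
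$L$ and extend it to an analytic self-adjoint section of $\End_B(V)$. By Rellich's
theorem the eigenprojections of this section are analytic. So $e$ extends to an
analytic family of projections, with images $L_q$. The dimensions of the spaces
$\Hom_B(L'_q,L_q\ot V)$ are ranks of analytic idempotents, hence constant. Thus
the $L_q$ represent the simple objects of $\M$, and they have the classical fusion
rules.

Choose analytic orthonormal frames in all multiplicity spaces. Then $(\C,\M)$ is
described by a collection $\mathsf s(q)$ of unitary matrices, its $6j$-symbols,
analytic in $q$. The pair $(\C_{KZ},\M_{KZ})$ gives another such collection
$\mathsf s'(q)$. We have to show that they lie in one orbit of the group
$\mathcal G$ of changes of frames, which is a product of unitary groups.

By \cite[Theorem~C]{dnty2}, the Taylor series of $\mathsf s$ at $q=1$ is
equivalent, by a formal complex change of frames, to that of a KZ pair. In the
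non-Hermitian case this is $\mathsf s'$. In the Hermitian case a uniquely
determined real formal multiple of a fixed central element of $\ka$ is added to
$R(L,V)$. We claim that this multiple is zero.

The Chevalley involution for a Cartan subalgebra of $\ka$ commutes with $\theta$
and acts by $-1$ on the center of $\ka$. After composing with an element of $K$,
we get an automorphism with the same properties which preserves $\h$ and
$\mathcal R^+$. It is the product of a symmetry of the Satake diagram and an
element of the torus, so it acts on $\U_q(\g)$. It permutes the generators $B_i$
up to scalars, since it does so at $q=1$ and the powers of $q$ in $B_i$ are
symmetric. Hence it preserves the pair $(\C,\M)$ but changes the sign of the
multiple. This proves the claim.

Now fix finitely many of the matrices. A real polynomial invariant of
$\mathcal G$ in their entries is a regular function on a product of general linear
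groups, invariant under complex changes of frames. Its values at $\mathsf s(q)$
and $\mathsf s'(q)$ are analytic functions with the same Taylor series, so they
agree for all $q$. Invariants separate the orbits of a compact group. Hence, for
each $q$, the closed subset of $\mathcal G$ which matches the chosen matrices is
nonempty. By compactness all these subsets have a common point.
\end{proof}

We identify the two pairs and denote the resulting braiding of $\C$ by
$\mathsf b$. For a module $Y$ and $E\in\C$, the $B$-module $Y\ot E$ becomes a
module by the rule
\[
x_{Y\ot E}=(1\ot\mathsf b_{V',E})\,(x_Y\ot1)\,(1\ot\mathsf b_{V,E})^{-1}.
\]
This is a right action of $\C$ on the category of modules.

\section{Monodromy representations}\label{sec:mon}

Fix $\xi\in\A$. Put $\theta_1=\theta$, $\theta_0=\Ad(q^{\xi})\,\theta\Ad(q^{-\xi})$ and
$\gamma=\theta_1\theta_0=\Ad q^{-2\xi}$. Define $\g\ot\g$-valued functions by
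\[
\varrho(u)=\sum_{n\in\ZZ}\frac{(1\ot\gamma^{-n})\,t}{u-2n},\qquad
r(u,v)=\varrho(u-v)+(1\ot\theta_0)\,\varrho(u+v),
\]
with symmetric summation. The component of $t$ on which $1\ot\gamma^{-1}$ has
eigenvalue $e^{2\pi ix}$ enters $\varrho(u)$ with the coefficient
\begin{equation}\label{eq:coef}
\frac\pi2\cot\frac{\pi u}2\quad(x=0),\qquad\qquad
\frac\pi2\,\frac{e^{\pi i(x-1/2)u}}{\sin(\pi u/2)}\quad(0<x<1).
\end{equation}
We have $\varrho(-u)=-\varrho(u)_{21}$, and $(1\ot\theta_0)\varrho(u)$ is a
symmetric tensor. Under the reflections $0\pm u$ and $1\pm u$, acting on $\g$ by
$\theta_0$ and $\theta_1$, the kernel $r(u,v)\,du$ is equivariant in each
variable. In particular, the second leg of $r(u,j)$ is fixed by $\theta_j$ for
$j=0,1$. With exponentially small errors,
\[
r(u,i\infty)=\pi i\,t^{\p_\xi},\qquad r(i\infty,v)=-\pi i\,t^{\ka_\xi}.
\]
Put $\chi(u)=\mathsf m\big((1\ot\theta_0)\varrho(2u)\big)$.

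Let $X$ be a Harish-Chandra module of $G_\xi$, and let $L_0,L_1$ be $K$-modules.
We make $q^\xi Kq^{-\xi}$ act on $L_0$ through $\Ad q^{-\xi}$. On the
finite-dimensional space $(L_0\ot V_1\ot\dots\ot V_n\ot L_1\ot X)^{K_\xi}$ consider
the operators
\[
H_k=\sum_{l\ne k}r(u_k,u_l)_{V_kV_l}+r(u_k,0)_{V_kL_0}+r(u_k,1)_{V_kL_1}
+\pi i\,t^{\p_\xi}_{V_kX}+\chi(u_k)_{V_k}.
\]
We only need $n\leqslant2$, and write $H(u)$ for $H_1$ when $n=1$. By
equivariance, $H(u)$ is odd under each of the two reflections, up to conjugation
by $\theta_j$ on $V$. Its residues $R_0$, $R_1$ at $u=0,1$ are the operators
$R(L_j,V)$ for $\theta_j$. On the invariants we have
$t^{\ka_\xi}_{VL_0}+t^{\ka_\xi}_{VL_1}=-C^{\ka_\xi}_V-t^{\ka_\xi}_{VX}$, and so
\begin{equation}\label{eq:inf}
H(i\infty)=\frac{\pi i}{2}\big(C^{\g_\xi}_{V\ot X}-C^{\g_\xi}_X\big).
\end{equation}

\begin{lem}\label{lem:flat}
The connection $d-\hbar(H_1du_1+H_2du_2)$ is flat.
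\end{lem}

\begin{proof}
The symmetries of $\varrho$ give $\partial_2H_1=\partial_1H_2$. Regard $[H_1,H_2]$
as a function of $u_1$. We may assume that $\theta$ acts on $V_1$. Near $u_1=u_2$
the polar parts of $H_1$ and $H_2$ are $\pm t_{V_1V_2}/(u_1-u_2)$. The sum of
their regular parts on the diagonal is the operator $H$ for the single module
$V_1\ot V_2$, which commutes with $t_{V_1V_2}$. So there is no pole.

At $u_1=j\in\{0,1\}$, the operator $H_2$ acts on $V_1\ot L_j$ through the diagonal
action of $\g^{\theta_j}$. Hence it commutes with the residue of $H_1$. At
$u_1=i\infty$, the operator $H_2$ acts on $V_1\ot X$ through the diagonal action
of $\g_\xi$, and $H_1$ tends to \eqref{eq:inf}; so they commute. By equivariance
the commutator is entire, is periodic up to unitary conjugation, and tends to $0$
at $\pm i\infty$. It vanishes by Liouville's theorem.
\end{proof}

We use regularized holonomy as in \cite{dr,nt}. Suppose that
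$dS/ds=(R+O(e^{-cs}))S$ as $s\to+\infty$, where $c>0$ and $R$ has purely imaginary
eigenvalues. Then there is a unique fundamental solution with $e^{-sR}S(s)\to1$.
Suppose that a flat connection on a polygon has this form in a logarithmic
coordinate transversal to each side, with $R$ constant along the side. Then it
induces a connection on each side, and the product of the regularized holonomies
around the boundary is $1$. Both facts follow by conjugating with $e^{sR}$, which
grows at most polynomially.

Let $\mathcal N$ be the category of $K$-modules regarded as a left
$\C_{KZ}$-module category, with the associator $\Psi^{-1}$ read in the opposite
order of the factors. A {\it balanced functor\/} is a bilinear functor $\B$ from
$\M_{KZ}\times\mathcal N$ to vector spaces, with natural isomorphisms
$\beta:\B(L_0\ot V,L_1)\to\B(L_0,V\ot L_1)$ which satisfy the pentagon identity
with the two associators. Put
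\[
\B_X(L_0,L_1)=(L_0\ot L_1\ot X)^{K_\xi},\qquad \beta=S_1^{-1}S_0\,q^{\xi}_V,
\]
where $S_0\sim u^{\hbar R_0}$ and $S_1\sim(1-u)^{\hbar R_1}$ solve $S'=\hbar HS$ on
$(0,1)$. The factor $q^\xi_V$ accounts for the twisted action on $L_0$.

\begin{prop}\label{prop:bal}
The functor $\B_X$ is balanced. If $X$ is unitary, then $\beta$ is unitary.
\end{prop}

\begin{proof}
Consider the connection on the triangle $0<u_1<u_2<1$, and blow up the corners
$(0,0)$ and $(1,1)$. By the proof of Lemma~\ref{lem:flat}, the sides $u_1=0$,
$u_2=1$ and $u_1=u_2$ carry the one-variable equations for the triples
$(L_0\ot V_1,V_2,L_1)$, $(L_0,V_1,V_2\ot L_1)$ and $(L_0,V_1\ot V_2,L_1)$. In the
coordinates $x=u_1/u_2$ and $u_2$, the side over $(0,0)$ carries the equation
\eqref{eq:cyc} for $\theta_0$. The residue along this side is
\[
R(L_0,V_1)+R(L_0\ot V_1,V_2)=R(L_0,V_1\ot V_2)+t_{V_1V_2},
\]
and this identity shows that the normalizations agree at its two ends. The corner
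$(1,1)$ is similar. The holonomy around the boundary gives the pentagon identity.

If $X$ is unitary, then $H(u)$ is self-adjoint for real $u$. Indeed,
$\p\cap{\rm Lie}\,G_\xi$ acts by self-adjoint operators on $V$ and by skew-adjoint
operators on $X$. Since $\hbar$ is imaginary, $\beta$ is unitary.
\end{proof}

For $\xi=0$ and $X=\CC$ we get a unitary balanced pairing
$\langle L_0,L_1\rangle=(L_0\ot L_1)^K$. It identifies the completion of $\M_{KZ}$
under direct sums with the linear functors on $\mathcal N$, compatibly with the
action of $\C_{KZ}$. So each balanced functor has the form
$\langle\Phi(L_0),L_1\rangle$ for a unique module functor $\Phi$. By
Theorem~\ref{thm:comp} it corresponds to a module.

We denote the module corresponding to $\B_X$ by $\F_\xi(X)$. The functor $\F_\xi$
is exact and preserves unitarity. The restriction of $\F_\xi(X)$ to $B$
corresponds to $\Ind_{K_\xi}^KX$, and $\F_0(\CC)$ is the trivial module $\CC$.

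\begin{prop}\label{prop:tens}
For real $X$ and $E\in\C$ there is a natural isomorphism
$\F_\xi(X)\ot E\cong\F_\xi(X\ot E)$.
\end{prop}

\begin{proof}
The left-hand side corresponds to $\B_X(L_0\ot E,L_1)$. Its balancing is the
composition of $\beta$ with the map
$\Psi^{-1}\,\mathsf b\,\Psi:(L_0\ot V)\ot E\to(L_0\ot E)\ot V$. Place $V$ at
$u\in(0,1)$ and $E$ at $v\in i(0,\infty)$, and blow up the corner $(0,0)$. By
\eqref{eq:inf} and the reality of $X$ and $X\ot E$, the coefficient of $d|v|$ at
$v=i\infty$ has imaginary eigenvalues. So regularized holonomy from $v=0$ to
$v=i\infty$, preceded by $q^\xi_E$, gives natural isomorphisms
$\B_X(L_0\ot E,L_1)\to\B_{X\ot E}(L_0,L_1)$.

The sides $u=0$ and $u=1$ carry these isomorphisms for the pairs $(L_0\ot V,L_1)$
and $(L_0,V\ot L_1)$. The side $v=0$ carries the balancing of $\B_X$. The side
$v=i\infty$ carries that of $\B_{X\ot E}$, because $r(u,i\infty)$ now acts on both
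$X$ and $E$. On the fifth side, deform the path of $v/u$ to the positive real axis
with a small half-circle above $1$. Its holonomy becomes
$\Psi^{-1}\,\mathsf b\,\Psi$. Hence the isomorphisms intertwine the balancings.
\end{proof}

\begin{prop}\label{prop:irr}
Let $X_\xi$ be real modules, given for finitely many $\xi\in\A$. Every submodule of
$\bigoplus\F_\xi(X_\xi)$ has the form $\bigoplus\F_\xi(X'_\xi)$ for submodules
$X'_\xi\subset X_\xi$. Hence the modules $\F_\xi(X)$, with $\xi\in\A$ and $X$ real
and irreducible, are irreducible and pairwise non-isomorphic.
\end{prop}

\begin{proof}
Let $\B'$ be a balanced subfunctor. Fix $L_0$, $L_1$ and a module $V$ on which
$\theta$ acts, and take the direct sum over $\xi$ of the equations $S'=\hbar HS$.
Let $s_j$ be the unitary involution of $V$ implementing $\theta_j$. The subspaces
\[
\E_0=q^\xi_V\,\B'(L_0\ot V,L_1),\qquad \E_1=\B'(L_0,V\ot L_1)
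\]
satisfy $S_0\E_0=S_1\E_1$. By naturality, $\E_j$ is stable under $R_j$ and $s_j$.
Let $y(u)$ be the exterior product of a basis in this space of solutions, and let
$a_j\in\RR$ be the trace of $R_j$ on $\E_j$. On the strip
$0<\operatorname{Re}u<1$ put
\[
\tilde y(u)=\Big(\sin\frac{\pi u}2\Big)^{-\hbar a_0}
\Big(\cos\frac{\pi u}2\Big)^{-\hbar a_1}\,y(u).
\]
The function $S_0(u)u^{-\hbar R_0}$ is holomorphic at $0$. By its uniqueness, the
substitution $u\mapsto-u$ conjugates it by $s_0$. So $\tilde y$ is holomorphic at
$0$ and $\tilde y(-u)=\pm s_0\tilde y(u)$. Similarly,
$\tilde y(2-u)=\pm s_1\tilde y(u)$. Thus $\tilde y$ extends by reflection to an
entire function whose norm is periodic.

By \eqref{eq:inf} and reality, the solutions grow at most polynomially as
$\operatorname{Im}u\to\pm\infty$ in the strip. The scalar factors are bounded
there. So $\tilde y$ is a polynomial, and then a constant. Therefore
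$\E_0=\E_1=S_0(u)\E_0$, and this space is stable under $H(u)$.

The functor $\B'(1,-)$ determines a $K$-submodule of
$\bigoplus\Ind_{K_\xi}^KX_\xi$. Apply the equality $\E_0=\E_1$ with $L_0=1$ to
vectors $v\in V^K$. It shows that this submodule is stable under multiplication by
the functions $k\mapsto\langle v',kq^\xi v\rangle$. These are the restrictions of
the representative functions on $U/K$ to the disjoint orbits
$Kq^\xi K/K\cong K/K_\xi$. By the Stone--Weierstrass theorem they give all
$K$-finite functions on the union of these orbits. So the submodule is
$\bigoplus\Ind_{K_\xi}^KX'_\xi$ for some $K_\xi$-submodules $X'_\xi$.

Every $L_0$ is a summand of some $V$, so $\B'(L_0,L_1)$ is the sum of the spaces
$(L_0\ot L_1\ot X'_\xi)^{K_\xi}$. These spaces are stable under $H(u)$, hence under
$t^{\p_\xi}_{VX}$. Every $K_\xi$-module embeds in some $L_1$, and we conclude that
$\p_\xi X'_\xi\subset X'_\xi$. For the last statement, apply the result to the
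graph of an isomorphism.
\end{proof}

Fix an interior point $\xi'$ of $\A$, so that $G_{\xi'}=MA$. Define the {\it
quantum principal series\/} by
\[
I_q(\si,\xi'+\eta)=\F_{\xi'}(\si\ot e^\eta),\qquad\eta\in\ag_\CC .
\]

\begin{prop}\label{prop:ps}
For each $\xi\in\A$ and a suitable minimal parabolic subgroup of $G_\xi$ we have
$\F_\xi(I_\xi(\si,\eta))\cong I_q(\si,\xi+\eta)$, as holomorphic families in
$\eta\in\ag_\CC$.
\end{prop}

\begin{proof}
Let $\xi$ be interior and put $g(u)=q^{(1-u)(\xi-\xi')}$. By \eqref{eq:coef}, the
kernel $r(u,v)$ for $\xi$ is obtained from that for $\xi'$ by applying
$\Ad g(u)\ot\Ad g(v)$. Also $t^{\p_\xi}_{VX}=\eta_V$. The substitution
$S=g(u)_V\,\widetilde S$ therefore turns the equation for $(\xi,\eta)$ into that
for $(\xi',\eta+\xi-\xi')$, and it matches the balancings.

For general $\xi$, let $\varrho^+$, $r^+$ and $\chi^+$ be the limits of our
functions as $\xi$ is approached from the interior. Let $\n_\xi$ be the sum of the
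root spaces of $\g_\xi$ for which the exponent $x$ in \eqref{eq:coef} tends to $0$
rather than $1$. Let $\rho_\xi$ be the half-sum of these roots with
multiplicities. Choose dual bases $x_j$ of $\n_\xi$ and $y_j$ of $\theta\n_\xi$.
Then
\begin{gather*}
\varrho^+-\varrho=\frac{\pi i}2\sum_j(y_j\ot x_j-x_j\ot y_j),\qquad
r^+-r=\frac{\pi i}2\sum_j(y_j-\theta y_j)\ot(x_j+\theta x_j),\\
\chi^+-\chi=\mathsf m(r^+-r)+\pi i\rho_\xi,\qquad
t^{\p_\xi}=t^{\ag}+\frac12\sum_j(y_j-\theta y_j)\ot(x_j-\theta x_j).
\end{gather*}
Let $X=I_\xi(\si,\eta)$ be induced from the parabolic subgroup with nilradical
$\n_\xi$. Evaluation at $1$ is a map $\ell:X\to\si$ which kills $\n_\xi X$ and has
$\ag$-weight $\eta+\rho_\xi$. It identifies the $K_\xi$-invariants with
$(L_0\ot V\ot L_1\ot\si)^M$.

Under $\ell$, the element $x_j-\theta x_j$ acting on $X$ may be replaced by
$-(x_j+\theta x_j)$. By invariance, it may then be replaced by $x_j+\theta x_j$
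acting on $L_0\ot V\ot L_1$. So $\pi i\,t^{\p_\xi}_{VX}$ becomes
\[
\pi i\,\eta_V+(r^+-r)_{VL_0}+(r^+-r)_{VL_1}+(\chi^+-\chi)_V .
\]
Thus $H(u)$ is the limit of the operators for interior points, and the first case
applies.
\end{proof}

\begin{cor}\label{cor:laur}
For $f\in\He_E$, the function $\tr(f\,|\,I_q(\si,\eta)_E)$ is a Laurent polynomial
on the torus $\ag_\CC/\Gamma$. It is invariant under $\widetilde W$, which acts on
$\si$ through $W$.
\end{cor}

\begin{proof}
The equation defining $I_q$ has the coefficient $H^0(u)+\pi i\,\eta_V$, with
$H^0(u)$ self-adjoint. By Gronwall's inequality, $\beta$ is an entire function of
$\eta$ of exponential type, and so is the trace. For $w\in W_\xi$, the modules
$I_\xi(\si,\eta)$ and $I_\xi(w\si,w\eta)$ have the same composition factors. By
Proposition~\ref{prop:ps} the trace is invariant under the reflections in all
walls of $\A$. In particular it is $\Gamma$-periodic, and so it is a Laurent
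polynomial.
\end{proof}

In particular, each $z\in Z$ acts on the line $I_q(1,\la)_1$ by a $W$-invariant
Laurent polynomial $z(\la)$.

\section{Partial traces}\label{sec:ptr}

For $f\in\He_E$ define $\ptr f\in Z$ as follows. If $y\in Y_1$, then
$y\ot1\in(Y\ot E)_E$, and $(\ptr f)\,y$ is the partial quantum trace over $E$ of
the map $f(y\ot1):E\to Y\ot E$.

The homomorphism $P_E\to P_1\ot E$ extending $e\mapsto1\ot e$ intertwines the maps
$\mathsf h\ot1$ on the two sides. Indeed, $\mathsf h$ kills the coefficients of
nontrivial simple objects. Hence
\begin{equation}\label{eq:tptr}
\tau(f)=\tau(\ptr f).
\end{equation}

\begin{lem}\label{lem:uniq}
Let $\ell$ be a linear functional on $Z$. Suppose that $\ell(fg)=\ell(\ptr(gf))$
for all $V\in\C$ and all natural maps $g:Y_1\to Y_V$ and $f:Y_V\to Y_1$. Then
$\ell=\ell(1)\,\tau$ on $Z$.
\end{lem}

\begin{proof}
Let $V$ be simple and spherical, and let $v:V\to1$ and $w:V^*\to1$ be nonzero
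$B$-maps. Put $g(y)=y\circ v$ and $f(y)=w_Y\circ(y\ot1)\circ\coev$. Then
$\phi_V=fg$ is the matrix coefficient of $V^*$ between an invariant vector and an
invariant covector. By Lemma~\ref{lem:sph} the $\phi_V$ form a basis of $Z$, and
$\tau(\phi_V)=0$ for $V\ne1$.

For $y\in Y_1$ we have
\[
f(y\ot1_V)=(w_Y\ot1)\big(y\ot\mathsf b_{V^*,V}^{-1}\coev\big).
\]
On the invariants of $V\ot V^*$ the tensor $t$ acts by $-C_V$, where $C_V$ is the
eigenvalue of the Casimir element. So
$\mathsf b^{-1}\coev=\vartheta\,\coev'$, where $\coev':1\to V^*\ot V$ is the other
standard coevaluation and $|\vartheta|=q^{C_V}$. Compose with $v$ and take the
partial trace. The zigzag identity gives $\ptr(gf)=\vartheta\,\phi_V$. If $V\ne1$,
then $\vartheta\ne1$, and therefore $\ell(\phi_V)=0$.
\end{proof}

Fix $E\in\C$. Let $\Pi$ be the set of pairs $(\si,\nu)$ such that $\si\ot e^\nu$
occurs in the classical module $E$ restricted to $MA$, and let $n_{\si\nu}$ be its
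multiplicity.

For a $(\g_\xi,K_\xi)$-module $X$ put
$X_E=\Hom_{K_\xi}(E,X)=(X\ot E^*)^{K_\xi}$. The natural endomorphisms of this
functor form the classical Hecke algebra $\He_E^\xi$. It is a finite module over
the center $\mathcal Z_\xi=\CC[\h_\CC]^{W_\xi^\CC}$ of $\U(\g_\xi)$. Partial traces
are defined as above, with values in
$Z_\xi=\He^\xi_1=\CC[\ag_\CC]^{W_\xi}$.

The algebra $Z_\xi$ acts on $X_E=(X\ot E^*)_1$. The module
$I_\xi(\si,\eta)\ot E^*$ is filtered by principal series. So the eigenvalues of
$Z_\xi$ on $I_\xi(\si,\eta)_E$ are the points $\eta-\nu$, with multiplicities
$n_{\si\nu}$. Let $e_\nu$ be the corresponding spectral projections. They are
rational in $\eta$, with poles on finitely many hyperplanes defined over $\RR$.

In the same way, $Z$ acts on $Y_E=(Y\ot E^*)_1$. For real $X$,
Proposition~\ref{prop:tens} gives a natural isomorphism
\begin{equation}\label{eq:ident}
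\F_\xi(X)_E\cong\F_\xi(X\ot E^*)_1=X_E .
\end{equation}
Under it, $z\in Z$ acts as the function $z(\xi+\,\cdot\,)$ of the operators in
$Z_\xi$. Indeed, a natural endomorphism of $X\mapsto X_1$ on real modules is given
by elements of the completions of $Z_\xi$ at real points. These are determined by
their action on the spherical principal series, which is given by
Proposition~\ref{prop:ps}.

It follows, first for real $\eta$ and then by analyticity, that the eigenvalues of
$z$ on $I_q(\si,\eta)_E$ are the $z(\eta-\nu)$, with multiplicities $n_{\si\nu}$.
Put $\VV_\mu=\CC\ot V_\mu\cong\F_0(V_\mu)$. For spherical $\mu$ these modules are
simple and pairwise non-isomorphic, so $Z$ acts on the lines $(\VV_\mu)_1$ by
distinct characters. Hence we can fix $z$ with $z(\la)$ nonconstant. Since $W$
acts irreducibly on $\ag$, the exponents of $z$ span $\ag$, and the functions
$z(\eta-\nu)$ are distinct for distinct $\nu$.

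The spectral projections of $z$ on $I_q(\si,\eta)_E$ will also be denoted by
$e_\nu$. They correspond to the classical ones under \eqref{eq:ident}. Each is a
polynomial in $z$ with coefficients rational on $\ag_\CC/\Gamma$. By
Corollary~\ref{cor:laur}, the function $\tr(fe_\nu\,|\,I_q(\si,\eta)_E)$ is rational
on this torus.

Introduce the Weyl denominators
\[
D_q(\La)=\prod_{\al\in\mathcal R^+}\big(q^{(\al,\La)}-q^{-(\al,\La)}\big),\qquad
D_\xi(\La)=\prod_{\al\in\mathcal R_\xi\cap\mathcal R^+}(\al,\La).
\]

\begin{prop}\label{prop:gen}
For $f\in\He_E$ we have
\[
(\ptr f)(\la)=\sum_{(\si,\nu)\in\Pi}\frac{D_q(\La_\si+\la+\nu)}{D_q(\rho_M+\la)}\,
\tr\big(fe_\nu\,|\,I_q(\si,\la+\nu)_E\big).
\]
The same formula holds for $f\in\He^\xi_E$, with $D_\xi$ and $I_\xi$ in place of
$D_q$ and $I_q$.
\end{prop}

\begin{proof}
Both sides are rational on the torus. So it suffices to take $\la=\mu+\rho_A$,
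where $\mu$ is a spherical weight far from the walls and outside a given proper
Zariski closed set. Then $V_\mu\ot E$ is the sum over $\Pi$ of $n_{\si\nu}$ copies
of $V_{\mu'}$, where $\mu'+\rho=\La_\si+\la+\nu$. The module $\VV_{\mu'}$ is a
subquotient of $I_q(\si,\la+\nu)$.

Let $a_j:V_{\mu'}\to V_\mu\ot E$ be $n_{\si\nu}$ isometries with orthogonal ranges,
and let $y$ span $(\VV_\mu)_1$. The space
$(\VV_{\mu'})_E=(\VV_{\mu'}\ot E^*)_1$ is spanned by eigenvectors of $z$ of the
form $b\,(y'\ot1)$. Here $y'\in(\VV_{\mu''})_1$, and
$b:V_{\mu''}\ot E\to V_{\mu'}$ is a morphism of $\C$. The eigenspace for
$\mu''=\mu$ has the basis $a_j^*(y\ot1)$. Its dimension is $n_{\si\nu}$, so it
accounts for the whole image of $e_\nu$.

By naturality,
\[
f(y\ot1)=\sum_{\mu',\,j}a_j\,f\big(a_j^*(y\ot1)\big).
\]
The partial trace of $a_jb$ vanishes for $\mu''\ne\mu$. That of $a_ja_k^*$ equals
$\delta_{jk}\dim_qV_{\mu'}/\dim_qV_\mu$. The $q$-dimension formula now gives the
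result. The same proof applies to $G_\xi$ and its finite-dimensional modules.
\end{proof}

Let $\w_\xi(\la)=1/(\mathbf c(\la)\mathbf c(-\la))$, where $\mathbf c$ is the
Harish-Chandra function of $G_\xi$. By the Gindikin--Karpelevich formula
\cite[Chapter~IV]{he2}, this is a positive constant times the product, over the
indivisible roots $\al\in\Sigma_\xi$ of both signs, of the factors
\begin{equation}\label{eq:gk}
\frac{\Gamma\big(\frac12(\la_\al+\frac12m_\al+1)\big)\,
\Gamma\big(\frac12(\la_\al+\frac12m_\al+m_{2\al})\big)}{\Gamma(\la_\al)} .
\end{equation}
Its quantum counterpart is the Macdonald--Koornwinder weight
\begin{equation}\label{eq:w}
\w(\la)=\prod_{\al}\frac{(x^2;p^2)_\infty}
{\big(p^{\,m_\al/2+1}x,\ p^{\,m_\al/2+m_{2\al}}x,\ -px,\ -p^{\,m_{2\al}}x;\,p^2\big)_\infty},
\end{equation}
where $x=q^{2(\al,\la)}$, $p=q^{2(\al,\al)}$, and $\al$ runs over all indivisible
roots of $\Sigma$. If $m_{2\al}=0$, the factor reduces to
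$(x;p)_\infty/(p^{\,m_\al/2}x;p)_\infty$. The function $\w$ is
$\widetilde W$-invariant, holomorphic near $i\ag$, and nonnegative on $i\ag$. Put
\begin{equation}\label{eq:je}
j_\xi(\La)=\frac{D_q(\xi+\La)}{D_\xi(\La)},\qquad
\ve_\xi(\la)=\frac{\w(\xi+\la)}{\w_\xi(\la)\,j_\xi(\rho_M+\la)} .
\end{equation}
The function $j_\xi$ is $W^\CC_\xi$-invariant, and it is holomorphic and nonzero
near $\h$.

\begin{lem}\label{lem:eps}
The function $\ve_\xi$ is $W_\xi$-invariant, and it is holomorphic and nonzero near
$\ag$. It is periodic under the lattice of all $\nu\in\ag$ such that $\nu_\al\in\ZZ$
for every $\al\in\Sigma$.
\end{lem}

\begin{proof}
Invariance is clear. At $\xi+\la$ we have $x=q^{2(\al,\xi)}p^{\la_\al}$. If
$q^{2(\al,\xi)}\ne\pm1$, the factor of \eqref{eq:w} has no zeros or poles for real
$\la$. If $q^{2(\al,\xi)}=1$, it has the same real zeros and poles as
\eqref{eq:gk}. If $q^{2(\al,\xi)}=-1$, it has the same real zeros and poles as
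$\Gamma(\la_{2\al}+\frac12m_{2\al})/\Gamma(\la_{2\al})$. Up to an exponential, this
is the factor of $\w_\xi$ for the root $2\al$, and it is $1$ if $2\al$ is not a root.
This proves the second claim.

By the explicit form of the Plancherel density \cite[Chapter~XIII]{kn}, the ratio
$\w_\xi(\la)/D_\xi(\rho_M+\la)$ is a constant times a product of factors
$(\tan\pi\la_\al)^{\pm1}$. So it is periodic. It remains to show that
\[
\varphi(\la)=\frac{\w(\la+\nu)}{\w(\la)}\cdot\frac{D_q(\rho_M+\la)}{D_q(\rho_M+\la+\nu)}
\]
equals $1$. This function is rational on $\ag_\CC/\Gamma$, and
$\varphi(\xi+\la)=\ve_\xi(\la+\nu)/\ve_\xi(\la)$. Every point is
$\widetilde W$-conjugate to a point of $\A+\ag$, so $\varphi$ has no zeros or poles.
Hence it is a monomial. Let $\la\to\infty$ inside the dominant chamber. By
\eqref{eq:w}, the first fraction tends to $q^{-2(\rho_A,\nu)}$. The second tends to
$q^{2(\rho_A,\nu)}$. So $\varphi=1$.
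\end{proof}

An irreducible real module $X$ of $G_\xi$ is a subquotient of some
$I_\xi(\si,\eta)$ with $\eta\in\ag$. Choose $\nu$ so that $\si\ot e^\nu$ occurs in
a finite-dimensional $G$-module, and put
\begin{equation}\label{eq:J}
J_\xi(X)=j_\xi(\La_\si+\eta)\,\ve_\xi(\eta-\nu).
\end{equation}
The elements $\exp\big(2\pi i\al/(\al,\al)\big)$, $\al\in\Sigma$, are central in $M$
and act on $\si$ by $e^{2\pi i\nu_\al}$. So two choices of $\nu$ differ by a period
of $\ve_\xi$. It follows that the function $\ve_\xi$ of the operators in $Z_\xi$
acts on $I_\xi(\si,\eta)_E$ by the scalar $\ve_\xi(\eta-\nu)$. This holds for generic
$\eta$ near $\ag$, and hence for all such $\eta$. Thus $J_\xi(X)$ is the scalar by
which $j_\xi\,\ve_\xi$ acts on any nonzero $X_E$, and it depends only on $X$.

For $f\in\He_E$ and $(\si,\nu)\in\Pi$ define the meromorphic function
\[
\omega_{\si\nu}(f)(\eta)=\tr\big(fe_\nu\,|\,I_q(\si,\eta)_E\big)\,
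\frac{D_q(\La_\si+\eta)}{D_q(\rho_M+\eta-\nu)}\;\w(\eta-\nu).
\]
This family is $\Gamma$-periodic and $W$-equivariant. For $f'\in\He^\xi_E$ define
$\omega^\xi_{\si\nu}(f')$ in the same way, using $I_\xi$, $D_\xi$ and $\w_\xi$. Its
poles lie on a locally finite family of hyperplanes defined over $\RR$, with orders
bounded independently of $f'$.

\begin{lem}\label{lem:formal}
For $f\in\He_E$ and $\xi\in\A$ there is a natural endomorphism $\hat f$ of the
functor $X\mapsto X_E$ on real modules with the following properties. At each real
point $\eta$ we have the equality of formal expansions
\[
\omega_{\si\nu}(f)(\xi+\eta)=\omega^\xi_{\si\nu}(\hat f)(\eta),
\]
and for each irreducible real $X$ we have
$\tr(\hat f\,|\,X_E)=J_\xi(X)\tr(f\,|\,\F_\xi(X)_E)$.
\end{lem}

\begin{proof}
Transport $f$ by \eqref{eq:ident} and multiply it by $j_\xi\,\ve_\xi$. The
principal series over an infinitesimal neighborhood of a real point is a real
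module. So the first equality follows from Proposition~\ref{prop:ps} and
\eqref{eq:je}. The second is immediate.
\end{proof}

Let $\mathfrak m$ be a maximal ideal of $\mathcal Z_\xi$ at a real point. On the
modules killed by $\mathfrak m^N$, the endomorphism $\hat f$ agrees with an element
of $\He^\xi_E$. This follows from Yoneda's lemma, since the functor $X\mapsto X_E$
is represented by a projective module whose quotient by $\mathfrak m^N$ is a real
Harish-Chandra module. In particular, near $\xi+\ag$ the poles of
$\omega_{\si\nu}(f)$ lie on the translates by $\xi$ of the classical polar
hyperplanes.

\section{Plancherel theorem}\label{sec:pl}

We use Euclidean measure on all affine subspaces of $\ag_\CC$, and the unit mass
on a point. Define $\kappa$ by $\kappa^{-1}=\int_\A\w(\xi)\,d\xi$, and put
\[
\tau'(f)=\int_\A(\ptr f)(\xi)\,\w(\xi)\,d\xi,\qquad f\in\He_E .
\]
Our aim is to write $\tau'$ as an integral of characters. Lemma~\ref{lem:uniq}
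will then identify it with $\kappa^{-1}\tau$.

Choose a small generic $\epsilon\in\ag$. Replace $\A$ by the torus $i\ag/\Gamma$ and
shift it by $\epsilon$. Proposition~\ref{prop:gen} gives
\begin{equation}\label{eq:shift}
\tau'(f)=\frac1{|W|}\sum_{(\si,\nu)\in\Pi}\ \int_{\epsilon+\nu+i\ag/\Gamma}
\omega_{\si\nu}(f)(\eta)\,d\eta .
\end{equation}

We recall the residue procedure of \cite{ho,op}. Fix a ball in $\ag$ about $0$
containing the points $\epsilon+\nu$. Let $\mathcal S$ be a finite $W$-stable set of
real affine hyperplanes which contains the real parts of all polar hyperplanes over
this ball, both for $\omega_{\si\nu}$ and for all $\omega^\xi_{\si\nu}$. We may assume
that the points $\epsilon+\nu$ avoid $\mathcal S$. A {\it flat\/} is $\ag$ or an
intersection of members of $\mathcal S$ which meets the ball. Its {\it center\/} is
its point nearest to $0$.

Move the real part of the contour from $\epsilon+\nu$ along a generic path to a
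point close to $0$. When the path crosses a member of $\mathcal S$, Cauchy's theorem
in the normal direction produces integrals of residues over the polar hyperplanes
with that real part. Move these contours inside the flat to a point close to its
center, and continue by induction on the dimension. Finally, let the chosen points
tend to the centers along segments. We obtain
\begin{equation}\label{eq:res}
\int_{\epsilon+\nu+i\ag}g\,\omega\,d\eta=\sum_c\big\langle T^\nu_c[\omega],\,g\big\rangle,
\end{equation}
where $c$ runs over the centers. The distribution $T^\nu_c[\omega]$ on $c+i\ag$ is a
finite sum of derivatives of boundary values of iterated residues of $\omega$.

We use \eqref{eq:res} in two situations. In the first, $\omega=\omega_{\si\nu}(f)$,
$g=1$, and $i\ag$ is replaced by $i\ag/\Gamma$. In the second,
$\omega=\omega^\xi_{\si\nu}(f')$ and $g$ is a polynomial times a Gaussian. The same
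paths serve in both.

By construction, the restriction of $T^\nu_c[\omega]$ to an open subset of $c+i\ag$
depends only on $\omega$ near this subset. The construction also commutes with
multiplication by holomorphic functions. In the second situation the distribution is
tempered. It is supported on a finite union of sets $c+i\mathsf L$, with linear
subspaces $\mathsf L\perp c$. We often translate it by $-c$ to $i\ag$.

Normalize the Haar measure of $G_\xi$ so that its spherical Plancherel measure is
$|W_\xi|^{-1}\w_\xi(\la)\,d\la$ on $i\ag$. Let $\mu_\xi$ be its Plancherel measure.
By Harish-Chandra's theorem~\cite{hc}, $\mu_\xi$ is carried by the series
$\Ind_P(\delta\ot e^\eta)$. Here $P$ is a standard cuspidal parabolic subgroup,
$\delta$ is a discrete series representation, and $\eta\in i\ag_P\subset i\ag$. On
each series $\mu_\xi$ has a continuous density of polynomial growth. The
infinitesimal character is $\La_\delta+\eta$, with $\La_\delta$ real and orthogonal
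to $\ag_P$. Only finitely many series contain a $K_\xi$-type of $E$.

Let ${\rm Disc}(F)$ be the set of discrete series representations of $G_\xi$ modulo
$\exp\ag_F$, where $F$ is the open face containing $\xi$. They are real modules, and
they give the series with $P=G_\xi$. On the series $\delta\ot e^\eta$,
$\eta\in i\ag_F$, the measure is $d(\delta)\,d\eta$, where $d(\delta)$ is the formal
degree.

Let $\Xi\subset\h$ be the union of the $W^\CC_\xi$-orbits of the points $\La_\si+c$
and of the points $\La_\delta$ for the finitely many series just mentioned. Let
$\mathcal O$ be the ring of germs at $\Xi$ of $W^\CC_\xi$-invariant holomorphic
functions, and put $\He^{\rm an}=\He^\xi_E\ot_{\mathcal Z_\xi}\mathcal O$. For
$f'\in\He^{\rm an}$, the functions $\omega^\xi_{\si\nu}(f')$ are defined near the
centers. The trace $\tr(f'|X_E)$ is defined for those $X$ in the Plancherel series
whose infinitesimal character $\La_X$ has a small imaginary part
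$\La_X^{\rm im}\in i\h$.

\begin{prop}\label{prop:class}
Let $f'\in\He^{\rm an}$, and let $\psi$ be a smooth $W^\CC_\xi$-invariant function on
$i\h$ supported sufficiently close to $0$. For any choice of $\epsilon$ and of the
paths,
\[
\frac1{|W_\xi|}\sum_{\si,\nu,c}\big\langle T^\nu_c[\omega^\xi_{\si\nu}(f')],\,\psi\big\rangle
=\int\psi(\La_X^{\rm im})\,\tr(f'\,|\,X_E)\,d\mu_\xi(X).
\]
\end{prop}

\begin{proof}
First let $f'\in\He_E^\xi$, and let $g(\La)=Q(\La)\,e^{(\La,\La)}$ with
$Q\in\mathcal Z_\xi$. The operator $gf'$ is obtained by applying an invariant
differential operator to the heat kernel of the homogeneous vector bundle with fiber
$E$. So it acts on $X_E$ by
\[
y\mapsto\int_{G_\xi}x_X\circ y\circ\mathsf k(x)\,dx,
\]
where $\mathsf k:G_\xi\to\End E$ is smooth and, with its derivatives, decreases
faster than any exponential; cf.~\cite{bm}.

The partial trace of this operator is given by the $K_\xi$-biinvariant function
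$\tr(x_E\,\mathsf k(x))$. Its value at $x=1$ is $\tr\mathsf k(1)$. Apply the
Plancherel formula to $\mathsf k$ and the spherical Plancherel formula to this
function. We get
\[
\int g(\La_X)\tr(f'\,|\,X_E)\,d\mu_\xi(X)
=\frac1{|W_\xi|}\int_{i\ag}\ptr(gf')(\la)\,\w_\xi(\la)\,d\la .
\]
Proposition~\ref{prop:gen} applies to $gf'$, since on any finite set of
Harish-Chandra modules $g$ acts as a polynomial. Shift the contour by $\epsilon$ and
use \eqref{eq:res}. The right-hand side becomes
\[
\frac1{|W_\xi|}\sum_{\si,\nu,c}\big\langle T^\nu_c[\omega^\xi_{\si\nu}(f')],\
g(\La_\si+\,\cdot\,)\big\rangle .
\]

Regard both sides as distributions on $\h_\CC$, average them over $W^\CC_\xi$, and
subtract. We obtain tempered distributions $\mathcal U_b$ on $b+i\h$, $b\in\Xi$. Each
is supported on a finite union of sets $b+i\mathsf L$ with $\mathsf L\perp b$. Their
sum annihilates $Q(\La)e^{(\La,\La)}$ for all polynomials $Q$.

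We show that all $\mathcal U_b$ vanish, by the argument of~\cite{ho}. Otherwise,
choose $b$ of minimal norm with $\mathcal U_b\ne0$. Let $b'+i\mathsf L'$ be one of
the sets supporting another nonzero $\mathcal U_{b'}$. Since $b'$ is the unique point
of minimal norm in $b'+\mathsf L'$, we have $b\notin b'+\mathsf L'$. So there is a
real affine function which vanishes on $b'+i\mathsf L'$ and has no zeros on $b+i\h$.
A high power $Q_0$ of the product of these functions kills all the other
$\mathcal U_{b'}$. Then $Q_0\,\mathcal U_b$ annihilates all polynomials times the
Gaussian. These are dense in the Schwartz space, so $\mathcal U_b=0$, a
contradiction.

Now test the distributions $\mathcal U_b$ against $\psi$ multiplied by an element of
$\mathcal O$, and sum over $b$. This proves the statement for decomposable tensors
$f'\in\He^{\rm an}$, and hence in general.
\end{proof}

\begin{lem}\label{lem:an}
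For $f\in\He_E$ and $\xi\in F$ there is $f'\in\He^{\rm an}$ such that
\[
\omega^\xi_{\si\nu}(f')(\eta)=\omega_{\si\nu}(f)(\xi+\eta)
\]
near all the centers, and
$\tr(f'\,|\,\delta_E)=J_\xi(\delta)\tr(f\,|\,\F_\xi(\delta)_E)$ for all
$\delta\in{\rm Disc}(F)$.
\end{lem}

\begin{proof}
Consider tuples consisting of meromorphic germs indexed by $(\si,\nu,c)$, with a
fixed common denominator, and of numbers indexed by the $\delta$ with
$\delta_E\ne0$. They form a finitely generated module over the noetherian semilocal
ring $\mathcal O$. The left-hand sides, for $f'\in\He^{\rm an}$, form a submodule. By
Lemma~\ref{lem:formal} and the remark after it, the tuple of right-hand sides belongs
to this submodule modulo every power of the radical of $\mathcal O$. By Krull's
intersection theorem it belongs to the submodule.
\end{proof}

We can now put the local statements together. By \eqref{eq:shift} and \eqref{eq:res}
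we have $\tau'(f)=\langle T,1\rangle$, where
\[
T=\frac1{|W|}\sum_{\si,\nu,c}T^\nu_c[\omega_{\si\nu}(f)]
\]
is a distribution on $i\ag/\Gamma$. We test it on the functions
$\xi\mapsto\psi(q^{2\xi})$, where $\psi$ is a smooth class function on $U$. Their
restrictions to $\A$ separate points and admit partitions of unity.

Let $\xi\in\A$, and let $\psi$ be supported close to the class of $q^{2\xi}$. The test
function is then supported near the $|W|/|W_\xi|$ points of the orbit $W\xi$. The
function $y\mapsto\psi(q^{2(\xi+y)})$ on $i\h$ is $W^\CC_\xi$-invariant. By
equivariance, the contribution of $w\xi$ equals that of $\xi$ computed with
$\epsilon$ and the paths transformed by $w^{-1}$. By locality, Lemma~\ref{lem:an} and
Proposition~\ref{prop:class}, all these contributions are equal, and their sum is
\begin{equation}\label{eq:local}
\langle T,\psi\rangle=\int\psi\big(q^{2(\xi+\La_X^{\rm im})}\big)\,
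\tr(f'\,|\,X_E)\,d\mu_\xi(X),
\end{equation}
where $X$ ranges over the representations with small $\La_X^{\rm im}$.

A neighborhood of $\xi$ in $\A$ is identified with a neighborhood of $0$ in
$i\ag/W_\xi$. Up to a null set, each $i\ag_P$ is a union of $W_\xi$-translates of faces
of the same dimension. So \eqref{eq:local} is the integral of $\psi$ against a finite
measure near $\xi$ which has a continuous density on each open face. These local
measures agree on overlaps, by the Stone--Weierstrass theorem. They define a finite
measure on $\A$ of total mass $\tau'(f)$.

To find its density on a face $F$ at a point $\xi\in F$, use \eqref{eq:local} at this
very point. Only the series with $P=G_\xi$ contribute to $F$. By
Lemma~\ref{lem:an}, the density at $\xi$ is the sum of the terms
$d(\delta)J_\xi(\delta)\tr(f\,|\,\F_\xi(\delta)_E)$. Therefore
\begin{equation}\label{eq:almost}
\tau'(f)=\sum_F\int_F\ \sum_{\delta\in{\rm Disc}(F)}d(\delta)\,J_\xi(\delta)\,
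\tr\big(f\,|\,\F_\xi(\delta)_E\big)\,d\xi .
\end{equation}

The measure in \eqref{eq:almost} does not depend on $E$. Since the ordinary trace is
cyclic, the restriction of $\tau'$ to $Z$ satisfies the hypothesis of
Lemma~\ref{lem:uniq}. Hence $\tau'=\kappa^{-1}\tau$ on $Z$. By \eqref{eq:tptr} the same
holds on every $\He_E$. This gives the formula in our main theorem.

\begin{thm}\label{thm:main}
Let $0<q<1$. The modules $\F_\xi(\delta)$, where $\xi$ lies in an open face $F$ of
$\A$ and $\delta\in{\rm Disc}(F)$, are irreducible, unitary and pairwise
non-isomorphic. For all $E\in\C$ and $f\in\He_E$,
\[
\tau(f)=\kappa\sum_F\int_F\ \sum_{\delta\in{\rm Disc}(F)}d(\delta)\,J_\xi(\delta)\,
\tr\big(f\,|\,\F_\xi(\delta)_E\big)\,d\xi .
\]
The factor $J_\xi(\delta)$ is given by \eqref{eq:w}, \eqref{eq:je} and \eqref{eq:J},
and it is positive.
\end{thm}

\begin{proof}
The first statement is contained in Propositions~\ref{prop:bal} and~\ref{prop:irr}.
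Only positivity remains. The nonzero spaces $\F_\xi(\delta)_E$ are pairwise
inequivalent irreducible $*$-representations of $\He_E$ of bounded dimension. The
completion of $\He_E$ in these representations is a separable $C^*$-algebra of
type~I. By the formula, $\tau$ extends to a finite trace on it, which is positive. The
decomposition of a trace into irreducible characters is unique and is given by a
positive measure \cite[Section~8.8]{di}. So $J_\xi(\delta)\geqslant0$ for almost all
$\xi\in F$. By \eqref{eq:je} and Lemma~\ref{lem:eps} it is continuous on $F$ and
nowhere zero, hence positive.
\end{proof}

The point masses of the Plancherel measure are the modules lying over the vertices of
$\A$. For $E=1$ only the open face contributes. In that case the theorem says that the
Haar state on the zonal spherical functions is given by the weight \eqref{eq:w}, in
agreement with \cite{no,l04}.

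\begin{example}
Let $G=SL_2(\RR)$. The alcove is an interval, and $G_\xi=G$ at both ends. So the
regular representation consists of two families of principal series over the interval
and two copies of the discrete series. For a discrete series representation with lowest
$K$-type $\pm n$, $n\geqslant2$, the formula gives the mass
\[
\tfrac14\,(q^{-1}-q)\,(q^{1-n}-q^{n-1}).
\]
As a check, apply the theorem to the projection onto the $K$-type $n$. Twice this mass
must be the difference of the quantum dimensions of the $K$-types $n$ and $n-2$. This is
so, since the $K$-type $n$ has quantum dimension $\frac12(q^n+q^{-n})$.
\end{example}

Finally, consider the pair $(\mathfrak{sl}_{2n},\spa_{2n})$ with $n\geqslant2$. Up to the
usual changes of conventions, $B$ is the algebra $\U'_q(\spa_{2n})$ of \cite{no,mo}, and
the simple objects of $\M$ are among the modules $L(\la)$ classified in~\cite{mo}. Here
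$G=SL_n(\mathbb H)$ and $M=Sp(1)^n$. A representation $\si$ of $M$ is given by the
dimensions $k_1,\dots,k_n\geqslant1$ of its factors. Let $z_1,\dots,z_n$ be the
eigenvalues of $q^{2\xi}$, each of which occurs twice. Write $I_q(k,z)$ for
$I_q(\si,\xi)$.

\begin{cor}
For the double of $\U'_q(\spa_{2n})$ we have
\[
\tau(f)=\kappa'\sum_{k_1,\dots,k_n\geqslant1}\ \int\tr\big(f\,|\,I_q(k,z)_E\big)\,
\mathsf p(k,z)\,dz,
\]
where the integral is over the torus $|z_j|=1$, $z_1\cdots z_n=1$, the constant
$\kappa'$ is fixed by $\tau(1)=1$ on $Z$, and
\[
\mathsf p(k,z)=\prod_j\big(q^{-k_j}-q^{k_j}\big)\ \prod_{i<j}\ \prod_{\pm}
\Big(q^{\,k_i\pm k_j}+q^{-(k_i\pm k_j)}-\frac{z_i}{z_j}-\frac{z_j}{z_i}\Big).
\]
\end{cor}

\begin{proof}
If $\xi$ lies on a wall, then $G_\xi$ has a factor $SL_m(\mathbb H)$ with $m\geqslant2$.
Such a group has no discrete series, so only the open face contributes. There
$G_\xi=MA$ and $d(\si)=\dim\si$. All multiplicities $m_\al$ equal $4$, and $p=q^2$. So each
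factor of \eqref{eq:w} is $(1-x)(1-q^2x)$, and $\w(\la)$ is a constant multiple of
$D_q(\rho_M+\la)$. Thus $\ve_\xi$ is constant, and $d(\si)J_\xi(\si)$ is proportional to
$D_q(\xi+\La_\si)$. Expanding this product gives $\mathsf p(k,z)$. By
Corollary~\ref{cor:laur} we may replace the alcove by the torus.
\end{proof}

\end{document}
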